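\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcounter{clm}
\newcommand{\clm}[2]{\par\medskip\refstepcounter{clm}\label{#1}\noindent(\theclm) \emph{#2}\par\medskip}
\newcommand{\MWIS}{\textsc{MWIS}}

\title{Independent Sets in Theta-free Graphs\\ in Quasi-polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that \textsc{Maximum Weight Independent Set} can be solved in quasi-polynomial time in theta-free graphs, a class that contains all claw-free graphs and all even-hole-free graphs. In particular, the problem is not \textsf{NP}-hard in this class unless all of \textsf{NP} has quasi-polynomial time algorithms. The algorithm rests on a structure theorem: from every $n$-vertex theta-free graph one can delete a set of polylogarithmic stability number so that what remains has an extended strip decomposition in which each particle has at most $n/2$ vertices.
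\end{abstract}

\section{Introduction}

A \emph{theta} is a graph formed by two non-adjacent vertices and three paths between them, whose interiors are pairwise disjoint and have no edges between them. A graph is \emph{theta-free} if none of its induced subgraphs is a theta. Every theta contains an induced claw $K_{1,3}$. It also contains an even hole, because two of its three paths have the same parity. Theta-free graphs therefore generalize both claw-free graphs and even-hole-free graphs. They can be recognized in polynomial time \cite{CS}, but little is known about their structure; see \cite{MT} for a recent account.

A set of vertices is \emph{stable} (or \emph{independent}) if its members are pairwise non-adjacent. \textsc{Maximum Weight Independent Set} (\MWIS) asks for a heaviest stable set in a graph with integer vertex weights. The problem is tractable in both subclasses above, for unrelated reasons. In claw-free graphs it is solved in polynomial time by matching techniques \cite{Minty,NT,Sbihi}. For even-hole-free graphs, Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl \cite{CGHLS} constructed tree decompositions whose bags have polylogarithmic stability number. This gives a \emph{quasi-polynomial} time algorithm, that is, one with running time $2^{(\log n)^{O(1)}}$. A polynomial time algorithm for maximum independent set in even-hole-free graphs has appeared very recently \cite{EHF}.

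To our knowledge, the complexity of \MWIS{} in theta-free graphs has remained open, and all earlier algorithms exclude further induced subgraphs. The problem is polynomial in (theta, triangle)-free graphs \cite{ACHS} and in (theta, wheel)-free graphs \cite{RTV}. It is quasi-polynomial if pyramids and generalized prisms are excluded together with thetas \cite{CHLS}, and also if pyramids and the line graphs of the subdivisions of a fixed wall are excluded together with thetas \cite{CC}.

Tree decompositions cannot handle the whole class. Line graphs of walls are theta-free, and they have bounded degree and treewidth of order $\sqrt n$. For the same reason the subpolynomial bounds of \cite{CCEL}, which assume an excluded wall as an induced minor, do not apply. Nor is the class covered by the algorithm for graphs with no long induced claw \cite{GLMPPR}. Finally, the absence of induced subdivided walls does not make the problem easy in general, since it is \textsf{NP}-hard even when a fixed planar graph is excluded as an induced minor \cite{BC}.

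\smallskip\noindent\textbf{Our results.}
We show that line graphs are essentially the only obstacle to balanced separators of small stability number in theta-free graphs. The precise statement uses the extended strip decompositions of Chudnovsky and Seymour \cite{CS}, which we define in Section~\ref{sec:prelim}. Informally, such a decomposition presents a graph as a line graph whose vertices have been replaced by larger pieces. Certain unions of pieces are called particles. If \MWIS{} has been solved in each particle, then one matching computation solves it in the whole graph. We write $\alpha(X)$ for the size of a largest stable subset of $X$.

\begin{theorem}\label{thm:structure}
There is a constant $c$ with the following property. Every theta-free graph $G$ with $n\ge2$ vertices has a set $X\subseteq V(G)$ with $\alpha(X)\le c\log^c n$ such that $G\setminus X$ has an extended strip decomposition in which every particle has at most $n/2$ vertices. The set and the decomposition can be found in quasi-polynomial time.
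\end{theorem}

\begin{theorem}\label{thm:main}
\textsc{Maximum Weight Independent Set} can be solved in quasi-polynomial time in theta-free graphs.
\end{theorem}

The algorithm is deterministic and exact. As usual, a factor polynomial in the bit length of the weights is suppressed. Theorem~\ref{thm:main} decides the question of \textsf{NP}-hardness in the negative, unless every problem in \textsf{NP} can be solved in quasi-polynomial time. We do not obtain a polynomial time algorithm, and we have made no attempt to optimize the exponent of $\log n$.

\smallskip\noindent\textbf{Comparison with \cite{CGHLS}.}
Our proof follows the route taken in \cite{CGHLS} for even-hole-free graphs. Two non-adjacent vertices are first separated by a set whose size is polynomial in the clique number and $\log n$. Linear programming duality then removes the dependence on the clique number, and the resulting separators are used to shrink a dominated balanced separator. Two parts of that proof are not available here. Its bound for pairs of vertices relies on star cutsets given by wheels, which need not exist in theta-free graphs. Its dominated balanced separators do not exist in line graphs of walls. Theorems~\ref{thm:guarded} and~\ref{thm:dominated} replace these two parts.

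\smallskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} contains definitions and the results that we quote. Section~\ref{sec:outline} sketches the argument, and the later sections carry it out.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $\log$ has base $2$ unless another base is shown. We identify an induced subgraph with its vertex set. For $X\subseteq V(G)$, the set $N(X)$ consists of the vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. Two disjoint sets are \emph{complete} if all edges between them are present, and \emph{anticomplete} if none is. Paths are induced, and $P^*$ is the interior of the path $P$. A set \emph{separates} $a$ from $b$ if it contains neither of them and meets every path between them. The clique number of $G$ is denoted by $\omega(G)$.

Since $K_{2,3}$ is a theta, in a theta-free graph the common neighborhood of two non-adjacent vertices has stability number at most two. The first lemma is a variant of an argument of Wagon \cite{Wagon}.

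\begin{lemma}\label{lem:ramsey}
Let $G$ be theta-free with $\omega(G)\le t$. Two non-adjacent vertices have at most $2t^2$ common neighbors, and $|X|\le\alpha(X)^2t^2$ for all $X\subseteq V(G)$. Moreover, $G$ has no subgraph $K_{s,s}$, induced or not, with $s=9t^2$.
\end{lemma}

\begin{proof}
By Ramsey's theorem, a set of stability number at most two has size at most $\binom{t+2}{2}-1\le2t^2$. This gives the first assertion. Let $I$ be a largest stable subset of $X$. Each $u\in I$ forms a clique together with the vertices of $X$ whose only neighbor in $I$ is $u$. All remaining vertices of $X$ have two neighbors in $I$. Hence $|X|\le|I|t+\binom{|I|}{2}2t^2\le|I|^2t^2$. Finally, each side of a $K_{s,s}$ would contain a stable set of size three, and we would get an induced $K_{2,3}$.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $a\in V(G)$ and let $T$ be an induced tree in $G\setminus\{a\}$. If $a$ has at least three neighbors in $T$ and all of them are leaves of $T$, then $G$ contains a theta.
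\end{lemma}

\begin{proof}
A minimal subtree containing three of these leaves is a subdivided claw, in which $a$ is adjacent to the three leaves and to nothing else. Adding $a$ gives a theta.
\end{proof}

An \emph{extended strip decomposition} $(H,\eta)$ of $G$, which we abbreviate to \emph{strip decomposition}, consists of a graph $H$ and the following sets. There is a partition of $V(G)$ into possibly empty sets $\eta(u)$, $\eta(e)$ and $\eta(D)$, indexed by the vertices $u$, edges $e$ and triangles $D$ of $H$. For each end $u$ of each edge $e$ there is a set $\eta(e,u)\subseteq\eta(e)$. We require that $\eta(e,u)$ is complete to $\eta(f,u)$ for distinct edges $e,f$ at $u$, and that every other edge of $G$ between two sets of the partition joins
\begin{itemize}
\item $\eta(u)$ and $\eta(e,u)$, for an edge $e$ at $u$; or
\item $\eta(D)$ and $\eta(uv,u)\cap\eta(uv,v)$, for an edge $uv$ of $D$.
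\end{itemize}
Let $J(u)$ be the union of the sets $\eta(e,u)$ over the edges $e$ at $u$; we call these sets the \emph{parts} of $J(u)$. The \emph{particles} are the sets $\eta(u)$ and $\eta(D)$, and for every edge $e=uv$ the sets $\eta(e)\setminus(\eta(e,u)\cup\eta(e,v))$,
\[
A_e^u=\eta(u)\cup(\eta(e)\setminus\eta(e,v)),\qquad A_e^v=\eta(v)\cup(\eta(e)\setminus\eta(e,u)),
\]
\[
A_e=\eta(u)\cup\eta(v)\cup\eta(e)\cup\bigcup_{D\ni u,v}\eta(D).
\]
Every particle is contained in some $A_e$, or equals $\eta(u)$ for an isolated vertex $u$ of $H$. The definition gives
\[
N(A_e)\subseteq(J(u)\cup J(v))\setminus\eta(e),\qquad N(A_e^u)\subseteq(J(u)\setminus\eta(e))\cup\eta(e,v).\tag{$*$}
\]
The decomposition is \emph{rigid} if all sets $\eta(e,u)$ are non-empty and $\eta(u)\ne\emptyset$ for all isolated $u$. In that case $|V(H)|\le2|V(G)|$. A vertex $z$ is \emph{peripheral} if $\eta(e,u)=\{z\}$ for some vertex $u$ of degree one in $H$. Each $A_e$ contains at most two peripheral vertices.

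A strip decomposition restricts to any induced subgraph, by intersecting all its sets with that subgraph. It also extends to an additional component $C$, by adding an isolated vertex $u$ to $H$ with $\eta(u)=C$.

We quote four results. The first three are stated in this form in \cite{MMMOPRS}.

\begin{theorem}[Chudnovsky, Seymour \cite{CS}]\label{thm:tit}
Given a graph $G$ and $Z\subseteq V(G)$ with $|Z|\ge2$, one can find in polynomial time either an induced tree containing at least three vertices of $Z$, or a rigid strip decomposition of $G$ in which every vertex of $Z$ is peripheral.
\end{theorem}

\begin{theorem}[Chudnovsky, Pilipczuk, Pilipczuk, Thomass\'e \cite{CPPT}]\label{thm:threepaths}
Let $R_1,R_2,R_3$ be pairwise anticomplete paths, each with an end that is peripheral in a given strip decomposition. Then every particle is anticomplete to at least one of $R_1,R_2,R_3$.
\end{theorem}

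\begin{theorem}[Chudnovsky, Pilipczuk, Pilipczuk, Thomass\'e \cite{CPPT}]\label{thm:matching}
Given a weighted graph $G$, a strip decomposition $(H,\eta)$ of $G$, and a maximum weight stable set of every particle, one can find a maximum weight stable set of $G$ in time polynomial in $|V(G)|+|V(H)|$.
\end{theorem}

\begin{theorem}[Gy\'arf\'as \cite{Gyarfas}; see \cite{CPPT}]\label{thm:gyarfas}
In a connected graph $G$ one can find in polynomial time a path $P$ such that every component of $G\setminus N[P]$ has at most $|V(G)|/2$ vertices.
\end{theorem}

\section{Proof Outline}\label{sec:outline}

Most of the work goes into the following statement. Polylogarithmic bounds of this kind were known for even-hole-free graphs \cite{CGHLS} and for (theta, pyramid)-free graphs \cite{CC}.

\begin{theorem}\label{thm:pair}
There is a constant $c$ such that any two non-adjacent vertices of an $n$-vertex theta-free graph are separated by a set $Z$ with $\alpha(Z)\le c\log^cn$. Such a set can be found in quasi-polynomial time.
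\end{theorem}

As in \cite{CGHLS}, it suffices to bound the number of internally disjoint paths between the two vertices by a polynomial in $t=\omega(G)$ and $\log n$. The reason is that if no separator has small stability number, then there is a large flow that puts little weight on each clique. A random sample of its paths then induces a graph with small clique number in which the two vertices are still highly connected.

\paragraph{Separating two vertices.}
Consider $k$ internally disjoint paths from $a$ to $b$. Assume for now that $a$ and $b$ have a common neighbor that is anticomplete to all the interiors; we call it a guard. For each neighbor of $a$ on these paths, look at the set of paths in which it has a neighbor. The guard forces these sets to be nested, up to an error of $t^{O(1)}$. As in the local-to-global step of \cite{CGHLS}, the contradiction behind this comes from two large sets that are complete to each other.

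It follows that three pairwise non-adjacent neighbors of $a$ have neighbors in all but $t^{O(1)}$ of the paths. Two of them are then joined by $k-t^{O(1)}$ disjoint subpaths that use at most two thirds of the vertices, and $a$ is a guard for these subpaths. The loss is additive, so we can repeat the step $O(\log n)$ times. A guard is created at the start by a counting argument, whose larger loss is paid only once.

\paragraph{Finding the decomposition.}
We show separately that deleting the closed neighborhoods of at most $95$ vertices leaves a graph with a strip decomposition into particles of at most $n/2$ vertices. By Theorem~\ref{thm:pair}, every vertex outside a single clique can be cut off from any component with more than $n/2$ vertices by a set of small stability number. We delete that clique first, and then use these sets in place of the $95$ neighborhoods.

\subsection{Organization of the Proof}
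Section~\ref{sec:strips} has two lemmas on strip decompositions. We treat guarded paths in Section~\ref{sec:guarded} and remove the guard in Section~\ref{sec:clique}. Theorem~\ref{thm:pair} is proved in Section~\ref{sec:lp}. Section~\ref{sec:dominated} finds the $95$ vertices, and Section~\ref{sec:final} deduces Theorems~\ref{thm:structure} and~\ref{thm:main}.

\section{Cutsets from strip decompositions}\label{sec:strips}

Our first lemma says that in a sparse graph no vertex is highly connected to the peripheral vertices.

\begin{lemma}\label{lem:fan}
Let $\Gamma$ be a graph with no subgraph $K_{s,s}$, let $Z$ be a set of peripheral vertices in a strip decomposition $(H,\eta)$ of $\Gamma$, and let $b\in V(\Gamma)\setminus Z$. Then every family of paths from $b$ to $Z$ that are pairwise disjoint except for $b$ has fewer than $24s$ members.
\end{lemma}

\begin{proof}
For each non-isolated $u\in V(H)$, choose an edge $f(u)$ at $u$ whose part of $J(u)$ is largest, and let $S(u)$ be the union of the other parts. Then $|S(u)|<3s$. Indeed, if the largest part has size at least $s$, then $|S(u)|<s$. If all parts have size less than $s$ and $|J(u)|\ge3s$, then the parts can be arranged in two groups of total size at least $s$ each, which gives a $K_{s,s}$.

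\clm{c:big}{For every non-isolated $u$, there are at most $6s+2$ disjoint paths from $\eta(f(u),u)$ to $Z$.}

Write $f=f(u)=uv$. Let $U=A_f$ if $f(v)=f$. Otherwise let $U=A_f^u$, and note that then $\eta(f,v)\subseteq S(v)$. In both cases $\eta(f,u)\subseteq U\cup S(v)$, and $N(U)\subseteq S(u)\cup S(v)$ by $(*)$. So each of the paths meets $S(u)\cup S(v)$ or ends in $U\cap Z$. As $|U\cap Z|\le2$, this proves (\ref{c:big}).

\medskip
If $b\in\eta(u)$ for an isolated $u$, then there is no path from $b$ to $Z$. So let $b\in A_e$ with $e=uv$. At most two paths of the family end in $A_e$. By $(*)$, each of the others has a vertex different from $b$ in $J(u)\cup J(v)$. This vertex is in $S(u)\cup S(v)$ for fewer than $6s$ paths. By (\ref{c:big}), it is in one of the two largest parts for at most $12s+4$ paths. The total is less than $18s+6\le24s$.
\end{proof}

\begin{lemma}\label{lem:gate}
Let $\Gamma$ be a connected graph with a rigid strip decomposition $(H,\eta)$ in which three distinct vertices $o,x,x'$ are peripheral. Then there are sets $A,B\subseteq V(\Gamma)$, complete to each other, such that
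\begin{itemize}
\item $x,x'\notin A$;
\item every path from $o$ to $x$ or to $x'$ meets both $A$ and $B$; and
\item every vertex of $A\cup B$ is in a triangle of $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
The vertices $o,x,x'$ correspond to three distinct vertices of degree one in $H$. They lie in one component of $H$, because $\Gamma$ is connected. Start at the vertex $u_0$ corresponding to $o$, and follow a path $u_0,u_1,\dots,u_r$ through vertices of degree two until it reaches a vertex $u_r$ of degree different from two. The component is not a path, so $u_r$ has degree at least three. Put
\[
U=\bigcup_{i=1}^r\bigl(\eta(u_{i-1})\cup\eta(u_{i-1}u_i)\bigr),\qquad A=\eta(u_{r-1}u_r,u_r),\qquad B=J(u_r)\setminus A.
\]
Then $o\in U$, $A\subseteq U$, and $x,x'\notin U\cup\eta(u_r)$. No edge $u_{i-1}u_i$ lies in a triangle of $H$. Hence every vertex of $U$ with a neighbor outside $U$ is in $A$, and $N(U\cup\eta(u_r))\subseteq B$. This gives the first two statements. The third holds because $J(u_r)$ has at least three non-empty parts.
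\end{proof}

\section{Separating a pair of vertices: the guarded case}\label{sec:guarded}

In this section and the next, $G$ is a theta-free graph with $\omega(G)\le t$, and
\[
s=9t^2,\qquad M_1=(24s)^2t^2,\qquad M_2=38s^4t^2,\qquad L=(s+2)^2t^2,
\]
\[
M_3=L+sM_2+(2M_2+1)M_1+s,\qquad K=2t^2+3M_3.
\]
All these numbers are polynomial in $t$.

Let $a,b$ be distinct and non-adjacent. An \emph{$(a,b)$-linkage} is a set of paths from $a$ to $b$ with pairwise disjoint interiors. Its \emph{volume} is the total size of the interiors. A \emph{guard} of the linkage is a common neighbor of $a$ and $b$ that is anticomplete to all the interiors, and a linkage that has a guard is \emph{guarded}. We will prove:

\begin{theorem}\label{thm:guarded}
A guarded linkage of volume $m\ge1$ has at most $K(1+\log_{3/2}m)$ paths.
\end{theorem}

A linkage is \emph{long} if all its paths have length at least three. By Lemma~\ref{lem:ramsey}, any linkage becomes long after discarding at most $2t^2$ paths. For a path $P$ of a long $(a,b)$-linkage, its \emph{head} $x_P$ is the neighbor of $a$ in $P$, and its \emph{body} is $P^*\setminus\{x_P\}$. No head is adjacent to $b$, and $a$ is anticomplete to all bodies. We say that $P$ \emph{sees} $Q$ if $x_P$ has a neighbor in the body of $Q$. Let $F(P)$ be the set of paths of the linkage that $P$ sees; it contains $P$.

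\begin{lemma}\label{lem:see}
A long linkage with at least $M_1$ paths contains distinct paths $P,Q$ such that $P$ sees $Q$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{lem:ramsey} we can choose $24s$ paths whose heads form a stable set $Z$. Let $\Gamma$ be the subgraph induced by these paths, with $a$ deleted. The vertices of $Z$ have degree one in $\Gamma$, and they are the only neighbors of $a$ in $\Gamma$. By Lemma~\ref{lem:tree}, no induced tree of $\Gamma$ contains three of them. Theorem~\ref{thm:tit} gives a strip decomposition of $\Gamma$ in which they are all peripheral. The $24s$ paths from $b$ to $Z$ now contradict Lemma~\ref{lem:fan}.
\end{proof}

The next lemma is the only place where the guard is used.

\begin{lemma}\label{lem:nested}
Let $P,Q$ be paths of a long guarded linkage with distinct non-adjacent heads. If $|F(Q)|\le|F(P)|$, then $|F(Q)\setminus F(P)|<M_2$.
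\end{lemma}

\begin{proof}
Suppose not. Then both $F(Q)\setminus F(P)$ and $F(P)\setminus F(Q)$ have size at least $M_2$. Let $o$ be the guard, and write $x=x_P$ and $x'=x_Q$.

For each $R\in F(P)\setminus F(Q)$, form a path from $x$ to $b$ by moving from $x$ to its neighbor in the body of $R$ that is closest to $b$, and then following $R$. Call these paths and their interior vertices \emph{red}. Define \emph{blue} paths from $x'$ to $b$ in the same way, using $F(Q)\setminus F(P)$. All the interiors are pairwise disjoint. Moreover, $x$ has no blue neighbor and $x'$ has no red neighbor. The \emph{tail} of a red or blue path is its vertex adjacent to $b$.

\clm{c:tails}{There are $s$ red and $s$ blue paths, each of length at least three, whose $2s$ tails form a stable set.}

At most $2t^2$ paths of each color have length two, so at least $36s^4t^2$ of each color are longer. Among the tails of these, Lemma~\ref{lem:ramsey} gives a stable set of $2s$ red tails and a stable set of $6s^2$ blue tails. Two of the chosen red tails have at most two common neighbors among the chosen blue tails. So at least $6s^2-2\binom{2s}{2}\ge2s$ chosen blue tails have at most one neighbor among the chosen red tails. Split the red tails into two halves of size $s$. Each of those blue tails is anticomplete to one of the halves, so some half is anticomplete to $s$ of them. This proves (\ref{c:tails}).

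\medskip
Take the subgraph of $G$ induced by $o$ and the paths in (\ref{c:tails}). Add edges to make the neighborhood of $x$ a clique, do the same for $x'$, and call the result $\Gamma$. Every added edge joins two vertices of the same color, neither of which is a tail. Hence the red and blue paths remain induced, and neither $b$ nor $o$ is in a triangle of $\Gamma$.

\clm{c:notree}{No induced tree of $\Gamma$ contains $o$, $x$ and $x'$.}

Let $T$ be such a tree. As $N_\Gamma(x)$ is a clique, $T$ contains exactly one neighbor of $x$, and likewise for $x'$. Thus $T$ contains no added edge, and so it is an induced tree of $G$. The neighbors of $a$ in $T$ are $o,x,x'$, and all three are leaves, contrary to Lemma~\ref{lem:tree}. This proves (\ref{c:notree}).

\medskip
By Theorem~\ref{thm:tit} we may apply Lemma~\ref{lem:gate} to $\Gamma$; let $A,B$ be the resulting sets. Neither contains $b$ or $o$, and $x,x'\notin A$. Each red or blue path extends to a path ending in $o$, so $A$ contains an interior vertex of each of them. Since $B$ is complete to $A$, which has vertices of both colors, we get $x,x'\notin B$. So $B$ also contains an interior vertex of each of the paths. Now $s$ red vertices of $A$ are complete to $s$ blue vertices of $B$. The edges between them belong to $G$, contrary to Lemma~\ref{lem:ramsey}.
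\end{proof}

\begin{lemma}\label{lem:three}
A long guarded linkage with at least $L$ paths contains three paths with pairwise non-adjacent heads, each of which sees all but at most $M_3$ paths of the linkage.
\end{lemma}

\begin{proof}
Let $\mathcal T$ consist of $L$ paths $P$ with the largest values of $|F(P)|$. By Lemma~\ref{lem:ramsey} there are $P_1,\dots,P_{s+2}\in\mathcal T$ with pairwise non-adjacent heads, numbered so that $|F(P_1)|\ge\dots\ge|F(P_{s+2})|$. We claim that $P_1,P_2,P_3$ are as required. Otherwise more than $M_3$ paths lie outside $F(P_3)$. Let $\mathcal B$ be the set of paths outside $\mathcal T\cup F(P_3)\cup\dots\cup F(P_{s+2})$. Lemma~\ref{lem:nested} gives $|F(P_i)\setminus F(P_3)|<M_2$ for $i>3$, and hence
\[
|\mathcal B|\ge M_3-L-sM_2=(2M_2+1)M_1+s.
\]

\clm{c:heavy}{There are $s$ paths in $\mathcal B$ that each see at least $M_2$ paths of $\mathcal B$.}

If not, then at least $(2M_2+1)M_1$ paths of $\mathcal B$ each see fewer than $M_2$ paths of $\mathcal B$. Form a graph on them by joining two paths if one sees the other. This graph is $2M_2$-degenerate, so it has a stable set of size $M_1$, contrary to Lemma~\ref{lem:see}. This proves (\ref{c:heavy}).

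\medskip
Let $Q$ be one of the paths in (\ref{c:heavy}) and let $3\le i\le s+2$. Then $|F(Q)\setminus F(P_i)|\ge M_2$, and $|F(Q)|\le|F(P_i)|$ since $Q\notin\mathcal T$. By Lemma~\ref{lem:nested}, the heads of $Q$ and $P_i$ are adjacent. We have found a subgraph $K_{s,s}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:guarded}]
We use induction on $m$. Take a guarded $(a,b)$-linkage of volume $m$ with $k$ paths; we may assume $k>K$. Discard its paths of length two and apply Lemma~\ref{lem:three}. We obtain pairwise non-adjacent heads $x_1,x_2,x_3$ and a set $\mathcal Q$ of at least $k-K$ paths, such that each $x_i$ has a neighbor in the body of each $Q\in\mathcal Q$.

For every $Q\in\mathcal Q$, choose one neighbor of each $x_i$ in the body of $Q$, and let $Q_{ij}$ be the subpath of $Q$ between the chosen neighbors of $x_i$ and $x_j$. The two extreme chosen vertices are at distance at most $|Q^*|-2$ along $Q$, so
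\[
|Q_{12}|+|Q_{13}|+|Q_{23}|\le2(|Q^*|-2)+3\le2|Q^*|.
\]
Consequently $\sum_{Q\in\mathcal Q}|Q_{ij}|\le2m/3$ for some pair $i,j$. Each $Q_{ij}$ contains the interior of a path from $x_i$ to $x_j$. These paths form a non-empty $(x_i,x_j)$-linkage of volume at most $2m/3$, and $a$ is a guard for it. By induction,
\[
k-K\le K\bigl(1+\log_{3/2}(2m/3)\bigr)=K\log_{3/2}m.\qedhere
\]
\end{proof}

\section{Separating a pair of vertices: a bound using clique size}\label{sec:clique}

\begin{theorem}\label{thm:clique}
There is a constant $c$ such that any two non-adjacent vertices $a,b$ of an $n$-vertex theta-free graph $G$ with $\omega(G)\le t$ are separated by a set of size at most $c\,t^c\log^2n$.
\end{theorem}

\begin{proof}
By Menger's theorem it suffices to bound the number $k$ of paths in an $(a,b)$-linkage. Discard the paths of length two, and among the others choose as many as possible with pairwise non-adjacent heads, say $r$. By Lemma~\ref{lem:ramsey} we have $k\le2t^2+r^2t^2$. So it is enough to show that $r\le8M_1^2K(1+\log_{3/2}n)$. We may assume that $d=r/(2M_1)$ is at least two.

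Join two of the $r$ paths if one sees the other. By Lemma~\ref{lem:see} and Tur\'an's theorem, this graph has at least $\frac r2(\frac r{M_1}-1)$ edges. Since every path also sees itself, there are at least $rd$ ordered pairs $(P,Q)$ such that $P$ sees $Q$. By convexity there are at least $rd(d-1)/2\ge rd^2/4$ choices of a path $Q$ and an unordered pair of distinct paths that both see $Q$. Hence some two paths $P,P'$ see at least $d^2/(2r)=r/(8M_1^2)$ paths in common.

The body of each of these paths contains the interior of a path from $x_P$ to $x_{P'}$. This gives an $(x_P,x_{P'})$-linkage with guard $a$, and Theorem~\ref{thm:guarded} yields the required bound on $r$.
\end{proof}

\section{The proof of Theorem~\ref{thm:pair}}\label{sec:lp}

The method of this section is not new. The linear program and its rounding go back to Korchemna, Lokshtanov, Saurabh, Surianarayanan and Xue \cite{KLSSX}, and their use to reduce the clique number is from \cite{CGHLS}. Theta-free graphs can have exponentially many maximal cliques, so we use the containers of Chudnovsky, E~S and Lokshtanov \cite{CEL}, whose general theorem also gives the existence part of Theorem~\ref{thm:pair} from Theorem~\ref{thm:clique}. We include a proof because our case is short and we need an algorithm.

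\begin{lemma}\label{lem:containers}
Let $G$ be an $n$-vertex theta-free graph and let $h=1+\log_{3/2}n$. In time $n^{O(h)}$ one can find a family $\mathcal F$ of at most $(n+1)^h$ vertex sets, each of stability number at most $2h$, such that every clique is contained in a member of $\mathcal F$.
\end{lemma}

\begin{proof}
We recursively define a family $\mathcal F(U)$ covering the cliques of $U\subseteq V(G)$, with $\mathcal F(\emptyset)=\{\emptyset\}$. For $U\neq\emptyset$, let $W$ be the set of $v\in U$ with $|N[v]\cap U|>2|U|/3$.

If $W$ contains two non-adjacent vertices, let $C$ be their common neighborhood in $U$. Then $|C|>|U|/3$ and $\alpha(C)\le2$, and we put $\mathcal F(U)=\{C\cup F:F\in\mathcal F(U\setminus C)\}$.

Otherwise $W$ is a clique. Every clique of $U$ is contained in $W$ or in $N[v]\cap U$ for some $v\in U\setminus W$. We let $\mathcal F(U)$ consist of $W$ and the members of the families $\mathcal F(N[v]\cap U)$ with $v\in U\setminus W$.

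Each recursive call is on a set of size at most $2|U|/3$. So at most $h$ nested calls have a non-empty argument, and $\mathcal F=\mathcal F(V(G))$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Let $a,b$ be the two vertices. We may assume that they are in the same component. Take $\mathcal F$ and $h$ from Lemma~\ref{lem:containers}. Let $f$ be the minimum of $\sum_{F\in\mathcal F}y_F$ over all $y\ge0$ such that
\[
\sum_{F\in\mathcal F}y_F\,|F\cap P^*|\ge1\qquad\text{for every path $P$ from $a$ to $b$.}
\]
These constraints can be checked by a shortest path computation, so an optimal $y$ can be found in time polynomial in $n$ and $|\mathcal F|$.

\clm{c:lp}{$f\le(\log n)^{O(1)}$.}

We may assume $f\ge1$. By duality there are weights $\lambda_P\ge0$ on the paths from $a$ to $b$, of total $f$, such that $\sum_P\lambda_P|F\cap P^*|\le1$ for all $F\in\mathcal F$. Sample $\lceil f\rceil$ paths independently, choosing $P$ with probability $\lambda_P/f$. The probability that a fixed $F$ meets the interiors of at least $q$ samples is at most $\binom{\lceil f\rceil}{q}f^{-q}\le2^q/q!$. For some $q=O(\log^2n)$ this is less than $1/|\mathcal F|$. Hence there is an outcome in which every clique meets the interiors of fewer than $q$ samples.

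Let $G'$ be induced by the sampled paths. A clique contains at most two vertices of a path, so $\omega(G')\le2q$. By Theorem~\ref{thm:clique}, some set of size at most $c(2q)^c\log^2n$ separates $a$ from $b$ in $G'$. It meets the interior of every sample, and each of its vertices lies in fewer than $q$ samples. Therefore $f\le qc(2q)^c\log^2n$. This proves (\ref{c:lp}).

\medskip
Put $x(a)=x(b)=0$, and $x(v)=\min\{1,\frac1n+\sum_{F\ni v}y_F\}$ for all other $v$. Every stable set has $x$-weight at most $m=1+2hf$. Let $d(v)$ be the least $x$-weight of a path from $a$ to $v$; we ignore the vertices outside the component of $a$. Then $d(a)=0$, $d(b)\ge1$, and $d(v)\le d(u)+x(v)$ whenever $u,v$ are adjacent. For $0<\tau\le1$ let
\[
Z_\tau=\{v:d(v)-x(v)<\tau\le d(v)\}.
\]
This set contains neither $a$ nor $b$. On any path from $a$ to $b$, it contains the first vertex $v$ with $d(v)\ge\tau$. So $Z_\tau$ separates $a$ from $b$.

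\clm{c:round}{If $\tau$ is uniform in $(0,1]$, then the expectation of $\alpha(Z_\tau)$ is at most $8m(1+\log n)$.}

For integers $0\le i\le\log n$ and $j\ge0$, let $V_{ij}$ be the set of vertices $v$ with $2^{-i-1}<x(v)\le2^{-i}$ and $j2^{-i}<d(v)\le(j+1)2^{-i}$. These sets cover $Z_\tau$. If $|j-j'|\ge2$, then $V_{ij}$ is anticomplete to $V_{ij'}$. Treating even and odd $j$ separately, we get $\sum_j\alpha(V_{ij})\le2\cdot2^{i+1}m$. The set $Z_\tau$ meets $V_{ij}$ only if $(j-1)2^{-i}<\tau\le(j+1)2^{-i}$, which has probability at most $2^{1-i}$. Summing over $i$ and $j$ proves (\ref{c:round}).

\medskip
By (\ref{c:lp}) and (\ref{c:round}), there is an absolute constant $c'$ such that $\alpha(Z_\tau)\le c'\log^{c'}n$ for some $\tau$. There are only $O(n)$ distinct sets $Z_\tau$, and each can be tested against this bound by exhaustive search in quasi-polynomial time.
\end{proof}

\section{Dominated sets and strip decompositions}\label{sec:dominated}

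The idea of applying Theorem~\ref{thm:tit} to three subpaths of a Gy\'arf\'as path is due to Majewski et al.\ \cite{MMMOPRS}, who used it for graphs with no long induced claw. Their logarithmic number of neighborhoods was reduced to a constant in \cite{BMNP}. In our setting a long claw is not a contradiction. We therefore arrange for each leg of the claw to be hard to cut off, and then apply Theorem~\ref{thm:tit} a second time, at the center of the claw.

\begin{theorem}\label{thm:dominated}
Given an $n$-vertex theta-free graph $G$, one can find in polynomial time a set $Y\subseteq V(G)$ with $|Y|\le95$ and a strip decomposition of $G\setminus N[Y]$ in which every particle has at most $n/2$ vertices.
\end{theorem}

\begin{proof}
Call a set \emph{heavy} if it has more than $n/2$ vertices; any two heavy sets intersect. If $G\setminus N[Y]$ has no heavy component for some $Y$ with $|Y|\le95$, we use the decomposition with one isolated vertex of $H$ for each component. So assume that for every such $Y$ there is a heavy component $B(Y)$. Note that $B(Y')\subseteq B(Y)$ whenever $Y\subseteq Y'$.

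Define the \emph{rank} $\rho(Q)$ of a set $Q\subseteq V(G)$ as the least size of a set $Y$ with $|Y|\le95$ and $B(Y)\cap N[Q]=\emptyset$. If there is no such $Y$, put $\rho(Q)=96$. Rank is computable in polynomial time and monotone under inclusion. It also satisfies $\rho(Q\cup Q')\le\rho(Q)+\rho(Q')$, and $\rho(\{v\})\le1$ for every vertex $v$.

\clm{c:step}{Let $|Y|\le21$, and let $G'$ be an induced subgraph of $G$ containing $B(Y)$. Let $R_1,R_2,R_3$ be pairwise anticomplete paths in $G'$, each of rank at least $|Y|+3$, and let $z_i$ be an end of $R_i$. Then we can find either an induced tree of $G'$ containing $z_1,z_2,z_3$, or a decomposition of $G\setminus N[Y]$ as in the theorem.}

Apply Theorem~\ref{thm:tit} to $G'$ and $\{z_1,z_2,z_3\}$. We may assume that it returns a rigid strip decomposition in which these vertices are peripheral. If no particle is heavy, we restrict the decomposition to $B(Y)$ and extend it to the other components of $G\setminus N[Y]$, none of which is heavy.

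So suppose there is a heavy particle $A$. We may take $A=A_e$ for an edge $e=uv$, or $A=\eta(u)$ for an isolated $u$. In the first case let $Y_A$ consist of one vertex of $\eta(e,u)$ and one of $\eta(e,v)$, and in the second case let $Y_A=\emptyset$. By $(*)$ we have $N_{G'}(A)\subseteq N[Y_A]$. The set $B(Y\cup Y_A)$ is connected, lies in $G'$, meets $A$ and avoids $N_{G'}(A)$. Hence it is contained in $A$. By Theorem~\ref{thm:threepaths}, some $R_i$ is anticomplete to $A$. Then $\rho(R_i)\le|Y|+2$, a contradiction. This proves (\ref{c:step}).

\medskip
Theorem~\ref{thm:gyarfas}, applied to the component $B(\emptyset)$, gives a path $P$ such that $G\setminus N[P]$ has no heavy component. Thus $\rho(P)=96$. Adding a vertex to a set raises its rank by at most one. So, starting from one end of $P$, we can greedily cut off consecutive subpaths
\[
Q_1,\ P_1,\ \{v_1\},\ Q_2,\ P_2,\ \{v_2\},\ Q_3,\ P_3
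\]
with $\rho(Q_i)=7$ and $\rho(P_i)=24$. The procedure does not run out of vertices, because rank is subadditive and $3(7+24)+2<96$. The paths $R_i=Q_i\cup P_i$ are pairwise anticomplete. Let $z_i$ be the end of $R_i$ in $Q_i$.

Obtain $G_1$ from $G$ by deleting every vertex outside $R_1\cup R_2\cup R_3$ that has a neighbor in $Q_1\cup Q_2\cup Q_3$. Let $Y_1$ be the union of three sets that attain the ranks of $Q_1,Q_2,Q_3$. Then $|Y_1|\le21$ and $B(Y_1)\subseteq G_1$. By (\ref{c:step}) we may assume that we have an induced tree of $G_1$ containing $z_1,z_2,z_3$.

In $G_1$, all neighbors of a vertex of $Q_i$ lie in $R_i$. In particular $z_i$ has degree one, and the other vertices of $Q_i$ have degree two. A minimal subtree containing $z_1,z_2,z_3$ is therefore a subdivided claw. Deleting its center $a$ leaves three pairwise anticomplete paths $L_1,L_2,L_3$ with $Q_i\subseteq L_i$, and so $\rho(L_i)\ge7$. Let $x_i$ be the end of $L_i$ adjacent to $a$.

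Put $Y_2=\{a,x_1,x_2,x_3\}$, and obtain $G_2$ from $G$ by deleting all vertices of $N[Y_2]$ outside $L_1\cup L_2\cup L_3$. Then $B(Y_2)\subseteq G_2$. The neighbors of $a$ in $G_2$ are $x_1,x_2,x_3$, and each has degree one in $G_2$. By Lemma~\ref{lem:tree}, no induced tree of $G_2$ contains all three. Applying (\ref{c:step}) to $Y_2$, $G_2$ and the paths $L_i$ with their ends $x_i$, we obtain the required decomposition.
\end{proof}

\section{From pairs of vertices to strip decompositions}\label{sec:final}

It remains to replace the neighborhoods in Theorem~\ref{thm:dominated} by sets of small stability number. Separators of pairs are used for the same purpose, in the setting of tree decompositions, in \cite{CGHLS,CHLS}.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $p$ be the bound of Theorem~\ref{thm:pair}. For every two non-adjacent vertices $u,v$, compute a set $Z_{uv}=Z_{vu}$ that separates them and has $\alpha(Z_{uv})\le p$. Call $v$ \emph{detachable} if, for some $u$, the component of $G\setminus Z_{uv}$ containing $v$ has at most $n/2$ vertices. In that case fix such a set and call it $Z_v$. Of any two non-adjacent vertices at least one is detachable, so the vertices that are not detachable form a clique $C$.

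Apply Theorem~\ref{thm:dominated} to $G\setminus C$. We get a set $Y$ of at most $95$ detachable vertices and a strip decomposition of $G\setminus(C\cup N[Y])$ whose particles have at most $n/2$ vertices. Put
\[
X=C\cup\bigcup_{y\in Y}Z_y,
\]
so that $\alpha(X)\le95p+1$. Suppose that $G\setminus X$ has a component $B$ with more than $n/2$ vertices. For each $y\in Y$, the set $B$ lies in a component of $G\setminus Z_y$ that does not contain $y$, and hence $B\cap N[y]=\emptyset$. Thus $B\subseteq G\setminus(C\cup N[Y])$, and we can restrict the decomposition to $B$. Every other component of $G\setminus X$ has at most $n/2$ vertices, and we add an isolated vertex to $H$ for each of them. If there is no such $B$, we use only these isolated vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Graphs with at most one vertex are trivial. Otherwise compute $X$ and $(H,\eta)$ as in Theorem~\ref{thm:structure}. By construction $H$ has $O(n)$ vertices, so there are polynomially many particles.

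Go through all stable sets $S\subseteq X$; there are $n^{O(\log^cn)}$ of them. For each $S$, restrict the decomposition to $G_S=G\setminus(X\cup N(S))$. Its particles induce theta-free graphs with at most $n/2$ vertices, and we solve the problem in each of them recursively. Theorem~\ref{thm:matching} then gives a maximum weight stable set $I_S$ of $G_S$. The set $S\cup I_S$ has maximum weight among the stable sets of $G$ whose intersection with $X$ is $S$. We return the heaviest of the sets $S\cup I_S$.

Each call takes quasi-polynomial time apart from its recursive calls, and it makes quasi-polynomially many of those. The depth of the recursion is at most $1+\log n$. The total running time is therefore $2^{(\log n)^{O(1)}}$.
\end{proof}

\end{document}
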